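\documentclass[11pt,reqno]{amsart}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\Z{\mathbf{Z}}
\def\V{\mathcal{V}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Prescribing consecutive values of the \mbox{divisor function}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$ there is a constant $C$ such that a $k$-tuple of multiples of $2^C$ occurs infinitely often as $(d(n+1),\dots,d(n+k))$ unless it is ruled out by the primes up to $k$.
We also determine the logarithm of the least solution up to a constant factor.
In particular, every finite sequence of positive rationals occurs infinitely often as a block of ratios $d(n+1)/d(n)$.
This strengthens a theorem of Eberhard.
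\end{abstract}

\maketitle

Erd\H{o}s~\cite{Er} predicted that the ratios $d(n+1)/d(n)$ are dense in $(0,\infty)$.
After partial results in \cite{Hi,Ha,SP}, Eberhard~\cite{Eb} proved that each positive rational occurs among them infinitely often.
The prime $k$-tuple conjecture predicts much more: the values of $d$ themselves can be prescribed at any number of consecutive integers, provided that each value has a factor $2$ to spare once the small primes are accounted for.
We prove this unconditionally with a bounded power of $2$ in place of the factor $2$.

Throughout, $k\ge2$ and $C=(10k)^{16k^2}$.
Write $n_{\le k}$ for the largest divisor of $n$ with no prime factor exceeding $k$, and $\ell(A)$ for the least positive integer with exactly $A$ divisors.

\begin{theorem}\label{thm:main}
There is a constant $B=B(k)$ with the following property.
Let $A_1,\dots,A_k$ be positive multiples of $2^C$, and let $\ell=\max_i\ell(A_i)$.
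Then the following are equivalent.
\begin{enumerate}
\item For some $n\ge0$ we have $d((n+i)_{\le k})\mid A_i$ for all $i$.
\item For some $n\ge0$ we have $d(n+i)=A_i$ for all $i$.
\item For every $x\ge\ell^B$, at least $x/(\ell\log x)^B$ positive integers $n\le x$ satisfy $d(n+i)=A_i$ for all $i$.
\end{enumerate}
\end{theorem}

Thus a tuple of multiples of $2^C$ that occurs once occurs infinitely often.
Every solution has $n+k\ge\ell$, so the bound $\ell^B$ for the least one is best possible apart from the value of $B$.
Condition (1) holds, with $n=0$, whenever $d(i)\mid A_i$ for all $i$.
For $k\le7$ it always holds: take $n\equiv4\pmod{16}$ and $n\equiv0\pmod{105^2}$.
In particular $(d(n),d(n+1))$ attains \emph{every} pair of multiples of a fixed power of $2$ infinitely often.
For $k\ge8$ the condition can fail, since some $n+i$ is $4$ modulo $8$ and then $3\mid A_i$.

\begin{corollary}\label{cor:ratios}
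Let $q_1,\dots,q_{k-1}$ be positive rationals.
For large $x$ there are $\gg x/(\log\log x)^C$ positive integers $n\le x$ such that
\[
\frac{d(n+i+1)}{d(n+i)}=q_i\qquad(1\le i<k),
\]
where the implied constant depends on $k$ and the $q_i$.
Moreover, for coprime positive integers $a,b$, the least $n$ with $d(n+1)/d(n)=a/b$ satisfies $\log(n+1)\asymp\log(2\ell(a)\ell(b))$, with absolute implied constants.
\end{corollary}

Both results come from a statement about linear forms.
Call forms $L_i(n)=a_in+b_i$ $(1\le i\le k)$ with integer coefficients \emph{admissible} if all $a_i>0$, the numbers $b_i/a_i$ are distinct, and no prime divides $L_1(n)\cdots L_k(n)$ for all $n$.

\begin{theorem}\label{thm:forms}
Let $L_1,\dots,L_k$ be admissible.
There is a constant $B$, depending only on the forms, such that the following hold for all positive multiples $A_1,\dots,A_k$ of $2^C$, with $\ell=\max_i\ell(A_i)$.
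\begin{enumerate}
\item[(a)] For every $x\ge\ell^B$, at least $x/(\ell\log x)^B$ positive integers $n\le x$ satisfy $d(L_i(n))=A_i$ for all $i$.
\item[(b)] For large $x$ there are $\gg x/(\log\log x)^C$ positive integers $n\le x$ such that $d(L_i(n))/A_i$ is independent of $i$.
Here the implied constant depends on the forms and the $A_i$.
\end{enumerate}
\end{theorem}

The prime $k$-tuple conjecture is equivalent to the existence of infinitely many solutions in (a) for all even $A_i$, that is, with $C=1$.
We do not approach this value.
Nor do we reach the expected exponent $(k-1)/2$ of $\log\log x$ in Corollary~\ref{cor:ratios}.

The subject goes back to Erd\H{o}s and Mirsky~\cite{EM}, who considered equal consecutive values.
Heath-Brown~\cite{HB}, developing an idea of Spiro, proved that $d(n)=d(n+1)$ infinitely often, and Hildebrand~\cite{Hi} found $\gg x/(\log\log x)^3$ solutions up to $x$.
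Tao and Ter\"av\"ainen~\cite{TT} obtained an asymptotic formula at almost all scales; see Andreevski~\cite{An} for a related joint local limit theorem.
Their method gives much sharper counts than ours, but it concerns two integers with a typical number of prime factors.
The closest result to Theorem~\ref{thm:main} is due to Goldston, Graham, Pintz and Y{\i}ld{\i}r{\i}m~\cite{GGPY}, who showed that $d(n)=d(n+1)=A$ infinitely often whenever $24\mid A$.

The plan is to arrange $N^k$ candidates for $n$ in a grid, in such a way that all the numbers $L_i(n)$ come, up to fixed factors, from only $kN^{k-1}$ linear forms.
A sieve makes these forms almost prime, but does not say how many prime factors each has.
By planting cubes of primes we make different candidates succeed for different outcomes, so that every outcome suits some candidate.
Deriving many candidates from few forms, adjoining primes to the forms, and exploiting the failure of $d$ to be completely multiplicative are ideas from \cite{HB,GGPY,Eb}.
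The grid is a Besicovitch-type configuration, as in the arithmetic Kakeya problem~\cite{GR}, parametrized as in the generalized von Neumann theorem~\cite{GT1}.
The union bound in Lemma~\ref{lem:grid} is of a kind familiar from hat guessing games~\cite{ABST}.

We use one deep result.

\begin{theorem}[Green--Tao--Ziegler; {\cite[Main Theorem]{GT1}} with \cite{GT2,GTZ}]\label{thm:GTZ}
Let $\psi_1,\dots,\psi_J\colon\Z^D\to\Z$ be affine-linear forms whose linear parts are nonzero, have nonnegative coefficients, and are pairwise linearly independent.
Suppose that no prime divides all values of $\psi_1\cdots\psi_J$.
Then for large $Z$ there are $\gg Z^D/(\log Z)^J$ points of $\{1,\dots,Z\}^D$ at which every $\psi_j$ is prime.
\end{theorem}

We also need a standard almost-prime estimate (compare \cite[Chapter~10]{HR}), which we prove in the uniform version required.
As usual $\Omega$ counts prime factors with multiplicity.

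\begin{lemma}\label{lem:sieve}
For each $K\ge2$ there are $P_0\ge2K$ and $T_0$ with the following property.
Let $T\ge T_0$ and $F_v(t)=\beta_vt+\gamma_v$ $(1\le v\le K)$, where $\beta_v,\gamma_v$ are coprime positive integers not exceeding $T^{1/2}$ and every prime up to $P_0$ divides $\beta_v$.
Then for $\gg_K T/(\log T)^K$ positive integers $t\le T$, each $F_v(t)$ is squarefree with no prime factor below $T^{1/(80K)}$, and
\[
\sum_v\Omega(F_v(t))\le10K\log(20K).
\]
\end{lemma}

\begin{proof}
The fundamental lemma \cite[Theorem~6.9]{FI} states the following.
Suppose that a finite sequence has $X\nu(m)/m+r_m$ terms divisible by $m$, for each squarefree $m$ composed of primes below $z$, where $\nu$ is multiplicative, $0\le\nu(p)<p$, and
\begin{equation}\label{eq:dimension}
\prod_{w\le p<z}\Bigl(1-\frac{\nu(p)}p\Bigr)^{-1}\le2\Bigl(\frac{\log z}{\log w}\Bigr)^K\qquad(2\le w<z).
\end{equation}
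Put $\Pi=\prod_{p<z}(1-\nu(p)/p)$ and let $\sigma\ge9K+1$.
Then the number of terms with no prime factor below $z$ differs from $X\Pi$ by at most $2^{10}e^{9K-\sigma}X\Pi+\sum_{m\le z^\sigma}|r_m|$.

Take $z=T^{1/(80K)}$ and $\sigma=20K$, and let $\nu(m)$ count the roots of $\prod_vF_v$ modulo $m$.
Then $\nu(p)\le K$, and $\nu(p)=0$ for $p\le P_0$.
By Mertens' theorem \eqref{eq:dimension} holds if $P_0$ is large enough, and so $\Pi\gg_K(\log T)^{-K}$.
Sieve the values $\prod_vF_v(t)$, either for all $t\le T$ or for those in one class modulo a prime $p\in[z,T^{1/4}]$.
In both cases $|r_m|\le\nu(m)\ll_K m$, so the remainders contribute $O_K(T^{1/2})$.
Hence, for large $T$, the set $S$ of $t\le T$ for which no $F_v(t)$ has a prime factor below $z$ satisfies
\[
|S|\ge\tfrac12T\Pi,\qquad \#\{t\in S:p\mid F_v(t)\}\le3|S|/p\quad(z\le p\le T^{1/4}).
\]
Since $\sum_{z\le p\le T^{1/4}}1/p=\log(20K)+o(1)$, for at least half of the $t\in S$ there are at most $8K\log(20K)$ pairs $(v,p)$ with $p\le T^{1/4}$ and $p\mid F_v(t)$.
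As $F_v(t)\le2T^{3/2}$, each $F_v(t)$ has at most six further prime factors.
Finally, the number of $t\in S$ for which some $F_v(t)$ is not squarefree is at most
\[
K\sum_{z\le p\le2T^{3/4}}(T/p^2+1)=o(T\Pi).\qedhere
\]
\end{proof}

Now set
\[
r=(10k)^4,\qquad N=r^{k+1},\qquad K=kN^{k-1},\qquad C_0=7krN^{2k}.
\]
Since $20K\le r^{k^2}$, these numbers satisfy
\begin{equation}\label{eq:parameters}
r\ge20k\log(20K),\qquad r>2k\log(r+1),\qquad 7K\le C_0\le C-k^2.
\end{equation}
Call the elements $e=(e_1,\dots,e_k)$ of $\{1,\dots,N\}^k$ \emph{cells}.
The \emph{$i$-line} $v(e,i)$ through $e$ is the set of $N$ cells that agree with $e$ outside coordinate $i$.
Let $\V$ be the set of all lines, so that $|\V|=K$.

\begin{lemma}\label{lem:grid}
There are integers $s(e,i)\in\{0,\dots,r-1\}$, one for each cell $e$ and each $1\le i\le k$, with the following property.
For every function $c\colon\V\to\Z_{>0}$ with $\sum_vc(v)\le10K\log(20K)$ there is a cell $e$ such that
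\[
c(v(e,i))+s(e,i)=r\qquad(1\le i\le k).
\]
\end{lemma}

\begin{proof}
Choose the $s(e,i)$ uniformly and independently, and fix $c$.
By \eqref{eq:parameters} at most $K/(2k)$ lines have $c(v)>r$, and these cover at most $N^k/2$ cells.
Each remaining cell has the required property with probability $r^{-k}$, independently of the others.
So the probability that no cell has it is at most $\exp(-N^k/(2r^k))=\exp(-rN^{k-1}/2)$.
This event depends on $c$ only through $\min(c,r+1)$, for which there are at most $(r+1)^K$ possibilities.
By \eqref{eq:parameters} we have $(r+1)^K\exp(-rN^{k-1}/2)<1$.
\end{proof}

Fix such a choice of $s$.
We prove Theorem~\ref{thm:forms} under the weaker hypothesis that each $A_i$ is a multiple of $2^{C_0}$.
Unless stated otherwise, constants may depend on the forms but not on the $A_i$.

Put $a=a_1\cdots a_k$, $g_i=a/a_i$ and $h_i=g_ib_i$.
Then $g_iL_i(n)=an+h_i$, and the $h_i$ are distinct.
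Introduce integer variables $y$ and $u_j(b)$, for $1\le j\le k$ and $1\le b\le N$.
For each cell $e$ define
\[
\delta_e=\sum_{j=1}^ku_j(e_j),\qquad X_e=y-\sum_{j=1}^kh_ju_j(e_j).
\]
The expression
\[
Y_{v(e,i)}=X_e+h_i\delta_e=y+\sum_{j\ne i}(h_i-h_j)u_j(e_j)
\]
does not involve $e_i$, so it depends only on the line $v(e,i)$, as the notation indicates.
For distinct lines $v,v'$, the difference $Y_v-Y_{v'}$ is a nonzero linear form in the variables $u_j(b)$ alone.
This is clear for lines in the same direction.
If $v$ is an $i$-line and $v'$ is a $j$-line with $j\ne i$, then $Y_v$ involves one of the variables $u_j(b)$, while $Y_{v'}$ involves none of them.

We impose congruences on these variables, starting with the small primes.
Let $H=\max|h_i-h_j|$, let $P=\max(P_0,a,(H+1)^{k+1})$ with $P_0$ as in Lemma~\ref{lem:sieve}, and let $W$ be the product of the primes up to $P$.
Choose $n_0$ with every $L_i(n_0)$ coprime to $W$, and require that for all $b$
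\begin{equation}\label{eq:small}
u_1(b)\equiv1,\qquad u_j(b)\equiv0\quad(j\ge2),\qquad y\equiv an_0+h_1\pmod{aW}.
\end{equation}
Then $\delta_e\equiv1$ and $X_e\equiv an_0\pmod{aW}$.
For each $i$-line $v$ it follows that $Y_v/g_i$ is an integer coprime to $W$.
Moreover, if $\delta_e\mid X_e$ then $n_e=X_e/(a\delta_e)$ is an integer, and
\begin{equation}\label{eq:candidate}
L_i(n_e)=\frac{Y_{v(e,i)}}{g_i\delta_e}\qquad(1\le i\le k).
\end{equation}
The numbers $n_e$ will be our candidates.

Next we plant the cubes.
For each cell $f$ and each $i$ choose $s(f,i)$ primes exceeding $P$, all of these primes being distinct.
Call them \emph{marked} primes of \emph{type} $(f,i)$, and let $G\le krN^k$ be the total number of marked primes.
For a prime $p$ of type $(f,i)$ require that, modulo $p^4$,
\begin{equation}\label{eq:marked}
\begin{gathered}
y\equiv p^3,\qquad u_i(f_i)\equiv p^2,\qquad u_i(b)\equiv1\quad(b\ne f_i),\\
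u_j(f_j)\equiv0,\qquad u_j(b)\equiv p(H+1)^j\quad(j\ne i,\ b\ne f_j).
\end{gathered}
\end{equation}
Given a cell $e$, put $J=\{l\ne i:e_l\ne f_l\}$.
Then, modulo $p^4$, for every $j$,
\begin{align*}
\delta_e&\equiv u_i(e_i)+p\sum_{l\in J}(H+1)^l,\\
Y_{v(e,j)}&\equiv p^3+(h_j-h_i)u_i(e_i)+p\sum_{l\in J}(h_j-h_l)(H+1)^l.
\end{align*}
A sum $\sum_{l=1}^kc_l(H+1)^l$ with integers $|c_l|\le H$, not all zero, is nonzero and has absolute value less than $p$.
We therefore obtain the following valuations, where $j\ne i$ in the last column.
\[
\begin{array}{lccc}
\toprule
 &\ord_p\delta_e&\ord_pY_{v(e,i)}&\ord_pY_{v(e,j)}\\
\midrule
e_i\ne f_i,\ J=\emptyset&0&3&0\\
e_i\ne f_i,\ J\ne\emptyset&0&1&0\\
e_i=f_i,\ J=\emptyset&2&3&2\\
e_i=f_i,\ J\ne\emptyset&1&1&2\text{ if }J=\{j\},\text{ otherwise }1\\
\bottomrule
\end{array}
\]
Consequently, for all $e$ and all $j$,
\begin{equation}\label{eq:cubes}
\ord_p\frac{Y_{v(e,j)}}{\delta_e}=
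\begin{cases}
3&\text{if $j=i$ and $e\in v(f,i)\setminus\{f\}$},\\
0\text{ or }1&\text{otherwise}.
\end{cases}
\end{equation}
It is the exception at $e=f$ that lets us treat the cells of one line differently.

We now arrange that all the $\delta_e$ have the same number of prime factors.
The marked primes contribute a fixed amount, at most $2G$, to $\Omega(\delta_f)$.
Make up the difference from $2G$ by assigning new primes $p>P$ to the cell $f$, again all distinct, and requiring for each of them that
\begin{equation}\label{eq:padding}
\begin{gathered}
u_1(f_1)\equiv p,\qquad u_j(f_j)\equiv0\quad(j\ge2),\\
u_j(b)\equiv1\quad(1\le j\le k,\ b\ne f_j)
\end{gathered}
\end{equation}
modulo $p^2$.
Then $\ord_p\delta_f=1$, while $\delta_e\equiv\#\{j:e_j\ne f_j\}\not\equiv0\pmod p$ for $e\ne f$.

The conditions on $u=(u_j(b))$ in \eqref{eq:small}, \eqref{eq:marked} and \eqref{eq:padding} say that $u=u^0+Q_0\xi$ with $\xi\in\Z^{kN}$, where $Q_0$ is the product of the moduli and $u^0$ is a fixed vector with positive entries.
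On this class $\delta_e=D_e\psi_e(\xi)$, where $D_e$ is a fixed divisor of $Q_0$ with $\Omega(D_e)=2G$, and $\psi_e$ is an affine-linear form with integer coefficients whose values are coprime to $Q_0$.
The linear part of $\psi_e$ is $(Q_0/D_e)\sum_j\xi_j(e_j)$, and these are pairwise linearly independent.
If $p\nmid Q_0$, we can choose $\xi$ so that $u_1(b)\equiv1$ and $u_j(b)\equiv0\pmod p$ for all $b$ and all $j\ge2$, and then $p$ divides no $\psi_e(\xi)$.
So Theorem~\ref{thm:GTZ} applies.
Only $O(Z^{kN-1})$ points $\xi\in\{1,\dots,Z\}^{kN}$ satisfy $\psi_e=\psi_{e'}$ for some $e\ne e'$ or $Y_v=Y_{v'}$ for some $v\ne v'$.
Hence we may fix $u$ so that the $\psi_e$ are distinct primes and the integers $Y_v-Y_{v'}$ $(v\ne v')$ are nonzero.
From now on only $y$ varies, and $\Omega(\delta_e)=2G+1$ for every cell $e$.

Call the primes $\psi_e$ and the primes in \eqref{eq:padding} \emph{plain}.
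There are at most $(2G+1)N^k$ of them.
Each plain prime $p$ exceeds $P\ge 2K$ and divides exactly one $\delta_f$, to the first power.
There are $p$ classes of $y$ modulo $p^2$ with $p\mid X_f$, and at most $K$ of these have $p^2\mid Y_v$ for some $v$.
Require $y$ to lie in a fixed one of the others.

Together with \eqref{eq:small} and \eqref{eq:marked}, this confines $y$ to one class $y_0$ modulo an integer $Q$, namely $aW$ times the fourth powers of the marked primes and the squares of the plain primes.
On this class $\delta_e\mid X_e$ for every $e$: at the marked primes this follows from \eqref{eq:cubes}, and at the plain primes it holds by construction.
For each $i$-line $v$, the integer $Y_v$ is $g_iR_v$ times an integer coprime to $Q$, where $R_v$ is a fixed product of marked and plain primes.
If $e\in v$ then $\delta_e\mid R_v$.
By \eqref{eq:cubes}, every prime has exponent at most $1$ in $R_v/\delta_e$, except that the primes of type $(f,i)$ with $f\in v\setminus\{e\}$ have exponent $3$.
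Since $d(p^3)=2^{3-1}$, we conclude that
\begin{equation}\label{eq:offset}
d(R_v/\delta_e)=2^{\alpha_v+s(e,i)},\qquad\text{where}\quad
\alpha_v=\Omega(R_v)-(2G+1)-\sum_{f\in v}s(f,i).
\end{equation}
The integer $\alpha_v$ depends only on the line, and
\[
0\le r+\alpha_v\le r+3G+(2G+1)N^k\le C_0.
\]

Only now do the $A_i$ enter.
Let $\Delta=Q\prod_{v\ne v'}|Y_v-Y_{v'}|$.
Suppose that $m_v$ $(v\in\V)$ are positive integers, coprime to each other and to $\Delta$, such that
\begin{equation}\label{eq:multipliers}
d(m_v)=2^{-r-\alpha_v}A_i\qquad\text{for each $i$-line $v$}.
\end{equation}
Note that the right-hand side is an integer dividing $A_i$.
Put $M=\prod_vm_v$, and consider those $y\equiv y_0\pmod Q$ for which each $Y_v/m_v$ is an integer coprime to $m_v$.
They form $\prod_v\varphi(m_v)$ classes modulo $QM^2$.
For such $y$ a prime dividing $m_v$ divides no $Y_{v'}$ with $v'\ne v$, because it does not divide $\Delta$.
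Thus for each $i$-line $v$ we have
\[
Y_v=g_iR_vm_vF_v,\qquad (F_v,QM)=1.
\]

Parametrize one of these classes as $y=y_1+QM^2t$, where $y_1=O(M^2)$ is large enough that all $X_e$ and $Y_v$ are positive for $t\ge0$.
Each $F_v$ is then a linear form in $t$ with positive integer coefficients of size $O(M^2)$.
Its leading coefficient is a multiple of $W$ and a divisor of $QM^2$, so its two coefficients are coprime.
Suppose that $x\ge B_1M^6$, where $B_1$ is a sufficiently large constant.
Then Lemma~\ref{lem:sieve} applies with $T=x/(2QM^2)\ge x^{1/2}$.
For each $t$ that it provides, apply Lemma~\ref{lem:grid} to $c(v)=\Omega(F_v(t))\ge1$ to obtain a cell $e$.
Then $1\le n_e\le x$.
Writing $v=v(e,i)$, we find from \eqref{eq:candidate}, \eqref{eq:offset} and \eqref{eq:multipliers} that
\[
d(L_i(n_e))=d(R_v/\delta_e)\,d(m_v)\,d(F_v(t))=2^{s(e,i)+c(v)-r}A_i=A_i
\]
for every $i$.
Summing over the classes, we have found
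\begin{equation}\label{eq:count}
\gg\frac{x}{(\log x)^K}\prod_{v\in\V}\frac{\varphi(m_v)}{m_v^2}
\end{equation}
values of $y$, each of which yields a solution $n\le x$, and for each of which no $F_v$ has a prime factor below $x^{1/(160K)}$.
Since $y$ is determined by $e$ and $n_e$, a given $n$ arises from at most $N^k$ values of $y$.

To prove (a) we choose small multipliers $m_v$.
First observe that
\begin{equation}\label{eq:monotone}
A'\mid A\quad\Longrightarrow\quad\ell(A')\le\ell(A).
\end{equation}
Indeed, if $\ell(A)=\prod_pp^{\epsilon_p-1}$, we can write $A'=\prod_p\epsilon'_p$ with $\epsilon'_p\mid\epsilon_p$, and $\prod_pp^{\epsilon'_p-1}$ has $A'$ divisors.
Deal out the primes not dividing $\Delta$ cyclically, in increasing order, among the $K$ lines.
If $p_j$ denotes the $j$th prime, then the $j$th prime dealt to any line is at most $p_{Kj+O(1)}\le p_j^{O(1)}$.
For an $i$-line $v$, obtain $m_v$ from $\ell(2^{-r-\alpha_v}A_i)$ by replacing each $p_j$ in its factorization with the $j$th prime dealt to $v$.
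Then \eqref{eq:multipliers} holds, and $M\le\ell^{O(1)}$ by \eqref{eq:monotone}.
As $\ell\ge2$, part (a) follows from \eqref{eq:count}.

To prove (b) we sum over multipliers, allowing constants to depend on the $A_i$.
Fix $m_v$ as above, let $x$ be large, and put $\lambda=\lfloor\log\log x\rfloor$.
Let $\mathcal P$ be the set of primes up to $x^{1/\lambda^2}$ that do not divide $\Delta M$.
Let $m'_v$ $(v\in\V)$ be pairwise coprime products of $\lambda$ distinct primes from $\mathcal P$.
The integers $m_vm'_v$ satisfy \eqref{eq:multipliers} for the tuple $(2^\lambda A_1,\dots,2^\lambda A_k)$, and their product is $x^{o(1)}$, so \eqref{eq:count} applies to them.
Different choices of $(m'_v)$ give different values of $y$, since $m'_v$ is the product of the primes of $\mathcal P$ that divide $Y_v$.
The weights $(p-1)/p^2$ have sum at least $\lambda-3\log\lambda$ over $\mathcal P$, and any $K\lambda$ of them have sum at most $2\log\lambda$.
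Choosing the $K\lambda$ primes one at a time and using Stirling's formula, we get
\[
\sum_{(m'_v)}\prod_{v\in\V}\frac{\varphi(m'_v)}{(m'_v)^2}
\ge\biggl(\frac{(\lambda-5\log\lambda)^\lambda}{\lambda!}\biggr)^K
\ge\Bigl(\frac{e^\lambda}{\lambda^7}\Bigr)^K
\gg\frac{(\log x)^K}{(\log\log x)^{7K}}.
\]
Since $7K\le C$, this proves (b), and with it Theorem~\ref{thm:forms}.

We turn to Theorem~\ref{thm:main}, in which the implications $(3)\Rightarrow(2)\Rightarrow(1)$ are immediate.
Let $n$ be as in (1), and put $\kappa=2^k-1$ and $W_1=\prod_{p\le k}p^{\kappa+1}$.
Suppose that $p\le k$ and $p^{\kappa+1}\mid n+i$ for some $i$.
Then $\ord_p(n+j)=\ord_p(j-i)<\kappa$ for $j\ne i$.
Replacing the class of $n$ modulo $p^{\kappa+1}$ by $p^\kappa-i$ leaves these valuations unchanged and makes $\ord_p(n+i)+1=2^k$.
Doing this wherever necessary, we obtain $0\le n_1<W_1$ such that $\rho_i=(n_1+i)_{\le k}$ divides $\prod_{p\le k}p^\kappa$ and the odd part of $d(\rho_i)$ divides $A_i$.
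Since $d(\rho_i)\le2^{k^2}$ and $C\ge C_0+k^2$, the number $A_i/d(\rho_i)$ is an integer multiple of $2^{C_0}$.
The forms
\[
L_i(t)=(W_1t+n_1+i)/\rho_i\qquad(1\le i\le k)
\]
are admissible, because no prime $p\le k$ divides any of their values and each has just one root modulo a prime $p>k$.
Moreover $d(W_1t+n_1+i)=d(\rho_i)\,d(L_i(t))$.
Apply part (a), in the form proved above, to the numbers $A_i/d(\rho_i)$, and use \eqref{eq:monotone}.
Only finitely many systems of forms arise for each $k$, so (3) follows with $B$ depending only on $k$.

Finally, given $q_1,\dots,q_{k-1}$, choose $A_i$ divisible by $2^Cd(i)$ with $A_{i+1}/A_i=q_i$.
Condition (1) holds with $n=0$, and part (b), applied to the forms just constructed and the numbers $A_i/d(\rho_i)$, gives the first assertion of Corollary~\ref{cor:ratios}.
For the second, if $d(n+1)/d(n)=a/b$ in lowest terms then $a\mid d(n+1)$ and $b\mid d(n)$, so $n+1\ge\max(2,\ell(a),\ell(b))$ by \eqref{eq:monotone}.
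In the other direction, some prime $p\le2\ell(a)$ does not divide $\ell(a)$, whence $\ell(2^Ca)\le p^{2^C-1}\ell(a)\le(2\ell(a))^{2^C}$, and likewise for $b$.
Theorem~\ref{thm:main} with $k=2$ and $(A_1,A_2)=(2^Cb,2^Ca)$ now supplies a solution $n\le(2\ell(a)\ell(b))^{O(1)}$, as required.

\begin{thebibliography}{GGPY}

\bibitem[ABST]{ABST}
N.~Alon, O.~Ben-Eliezer, C.~Shangguan, and I.~Tamo,
\emph{The hat guessing number of graphs},
J. Combin. Theory Ser. B \textbf{144} (2020), 119--149.

\bibitem[An]{An}
J.~Andreevski,
\emph{A joint local limit theorem for prime divisor counting functions},
arXiv:2610.28328 (2026).

\bibitem[Eb]{Eb}
S.~Eberhard,
\emph{Ratios of consecutive values of the divisor function},
arXiv:2505.00727 (2025).

\bibitem[Er]{Er}
P.~Erd\H{o}s,
\emph{Some problems on number theory},
Congr. Numer. \textbf{54} (1986), 225--244.

\bibitem[EM]{EM}
P.~Erd\H{o}s and L.~Mirsky,
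\emph{The distribution of values of the divisor function $d(n)$},
Proc. London Math. Soc. (3) \textbf{2} (1952), 257--271.

\bibitem[FI]{FI}
J.~Friedlander and H.~Iwaniec,
\emph{Opera de cribro},
Amer. Math. Soc. Colloq. Publ., vol.~57, 2010.

\bibitem[GGPY]{GGPY}
D.~A. Goldston, S.~W. Graham, J.~Pintz, and C.~Y. Y{\i}ld{\i}r{\i}m,
\emph{Small gaps between almost primes, the parity problem, and some conjectures of Erd\H{o}s on consecutive integers},
Int. Math. Res. Not. IMRN (2011), no.~7, 1439--1450.

\bibitem[GR]{GR}
B.~Green and I.~Z. Ruzsa,
\emph{On the arithmetic Kakeya conjecture of Katz and Tao},
Period. Math. Hungar. \textbf{78} (2019), 135--151.

\bibitem[GT1]{GT1}
B.~Green and T.~Tao,
\emph{Linear equations in primes},
Ann. of Math. (2) \textbf{171} (2010), 1753--1850.

\bibitem[GT2]{GT2}
B.~Green and T.~Tao,
\emph{The M\"obius function is strongly orthogonal to nilsequences},
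Ann. of Math. (2) \textbf{175} (2012), 541--566.

\bibitem[GTZ]{GTZ}
B.~Green, T.~Tao, and T.~Ziegler,
\emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm},
Ann. of Math. (2) \textbf{176} (2012), 1231--1372.

\bibitem[HR]{HR}
H.~Halberstam and H.-E. Richert,
\emph{Sieve methods},
Academic Press, 1974.

\bibitem[Ha]{Ha}
E.~Hasanalizade,
\emph{Distribution of the divisor function at consecutive integers},
Bull. Aust. Math. Soc. \textbf{103} (2021), 244--247.

\bibitem[HB]{HB}
D.~R. Heath-Brown,
\emph{The divisor function at consecutive integers},
Mathematika \textbf{31} (1984), 141--149.

\bibitem[Hi]{Hi}
A.~Hildebrand,
\emph{The divisor function at consecutive integers},
Pacific J. Math. \textbf{129} (1987), 307--319.

\bibitem[SP]{SP}
J.-C. Schlage-Puchta,
\emph{On a problem by Erd\H{o}s and Mirsky on the ratio of the number of divisors of consecutive integers},
arXiv:2504.11463 (2025).

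\bibitem[TT]{TT}
T.~Tao and J.~Ter\"av\"ainen,
\emph{Quantitative correlations and some problems on prime factors of consecutive integers},
arXiv:2512.01739 (2025).

\end{thebibliography}

\end{document}
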